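\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\E{\mathbb E}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fd{\mathfrak d}
\def\ff{\mathfrak f}\def\fn{\mathfrak n}\def\fp{\mathfrak p}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cT{\mathcal T}\def\cZ{\mathcal Z}\def\cJ{\mathcal J}
\def\nr{\operatorname{N}}\def\fin{{\rm fin}}\def\1{\mathbf 1}\def\e{\epsilon}

\title[Joint distribution of central $L$-values]{Relative trace formulas and the joint distribution of central $L$-values of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F67; Secondary 11F41, 11F72.}

\begin{document}

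\begin{abstract}
We study the pair $L(1/2,\pi)$, $L(1/2,\pi\otimes\eta)$, where $\eta$ is a quadratic character of a totally real field and $\pi$ runs over Hilbert newforms of large prime level. We prove unconditionally that (i) any two prescribed powers of the logarithm of the level are attained, up to bounded factors, with at least the order of frequency predicted by the Keating--Snaith conjecture, (ii) this is the true order for an open set of exponents, and (iii) with the weights of the relative trace formula, the logarithms satisfy a Gaussian local limit theorem on every scale tending to infinity, jointly with the Satake parameters.

\smallskip
Keywords: relative trace formulas, central $L$-values, non-vanishing, local limit theorems.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we use the explicit relative trace formula of Sugiyama and Tsuzuki \cite{ST} to find how often the two factors of a quadratic base change $L$-function have central values of given sizes. Let $F$ be a totally real field. Fix a weight $l=(l_v)_{v\mid\infty}$ with all $l_v\geq6$ even, and a non-trivial quadratic idele class character $\eta$ of conductor $\ff$. Let $\e(\eta)$ be the number of real places at which $\eta$ is odd. For a prime ideal $\fn\nmid\ff$, let $\cF$ be the set of cuspidal representations of ${\rm PGL}(2)$ over $F$ of weight $l$ and conductor $\fn$. Put
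\[
N=\nr(\fn),\quad \Lambda=\log\log N,\quad L_1=L_\fin(1/2,\pi),\quad L_2=L_\fin(1/2,\pi\otimes\eta).
\]
Both values are non-negative (\cite{Guo}). We always assume $\eta(\fn)=(-1)^{\e(\eta)}$, since otherwise $L_1L_2$ vanishes on all of $\cF$ (\cite[Lemma 6.3]{ST}). We count forms with the harmonic weights
\[
\omega(\pi)=\frac1{4D_F^{3/2}N}\Bigl\{\prod_{v\mid\infty}\frac{2\pi\,\Gamma(l_v-1)}{\Gamma(l_v/2)^2}\Bigr\}\frac{L_\infty(1/2,\pi)^2}{L(1,\pi;{\rm Ad})},
\]
whose total mass tends to a positive constant. If $L_1L_2\neq0$, we set
\[
z(\pi)=(\log L_1,\log L_2)\in\R^2 .
\]
Any condition on $z(\pi)$ includes the condition $L_1L_2\ne0$.

Fix a finite set $S$ of primes not dividing $\ff$, and a product $\cJ\subset[-2,2]^S$ of intervals of positive length. Write $\lambda_S(\pi)=(\lambda_\pi(\fp))_{\fp\in S}$ for the normalized Hecke eigenvalues. Extending \cite{RR} and \cite{FW}, Sugiyama and Tsuzuki showed that $\lambda_S(\pi)$, weighted by $\omega L_1L_2$, is equidistributed for an explicit measure $\mu_S^\eta$ (see \S2.1). They deduced that some $\pi\in\cF$ has $\lambda_S(\pi)\in\cJ$ and $L_1L_2\neq0$. This leaves open how many such forms there are and how large their $L$-values are. The conjectures of Keating and Snaith \cite{KS}, together with the expected independence of distinct twists, give an answer: among forms of root number $+1$, the coordinates of $z(\pi)$ should behave like independent Gaussians of mean $-\Lambda/2$ and variance $\Lambda$.

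Several parts of this picture are known. Over $\Q$, Kowalski, Michel and VanderKam \cite{KMV} proved simultaneous non-vanishing for a positive proportion of forms. Over $F$, a positive proportion for one $L$-function is due to Trotabas \cite{Tr} and to Wei, Yang and Zhao \cite{WYZ}. In families over $\Q$, Gaussian upper bounds were given by Hough \cite{Ho} and by Radziwi\l\l\ and Soundararajan \cite{RS1}, and Gaussian lower bounds under the Riemann hypothesis in \cite{RS2}. Weighted central limit theorems were found by Fazzari \cite{Fa} for $\zeta(1/2+it)$ and by Bui, Evans, Lester and Pratt \cite{BELP} for families of Dirichlet twists. These describe the logarithm on the scale $\sqrt\Lambda$. Arguin and Bailey (\cite{AB1}, \cite{AB2}) determined the order of large deviations of $\log|\zeta(1/2+it)|$.

Our first theorem treats the two central values jointly and locates each of them up to a bounded factor. Put $\1=(1,1)$, and let $\cT$ be the open triangle with vertices $(0,0)$, $(2,0)$, $(1,2)$.

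\begin{thm}\label{T1}
{\rm(1)} For every $A>0$ there is $C>0$ such that, for all large $N$ and uniformly in $\theta\in[-A,A]^2$,
\[
\omega\bigl\{\pi\in\cF:\ |z(\pi)-(\theta-\tfrac12\1)\Lambda|\leq C,\ \lambda_S(\pi)\in\cJ\bigr\}\gg\frac{(\log N)^{-|\theta|^2/2}}{\log\log N}.
\]
{\rm(2)} For every fixed $C$, the reverse estimate holds uniformly for $\theta$ in a compact subset of $\cT$.
\end{thm}

The right-hand side is the conjectured Gaussian density, up to a constant. For example, take $\theta=\frac12\1$ and a large constant $C$. The harmonic proportion of forms with $C^{-1}\leq L_1,L_2\leq C$ then has the exact order $(\log N)^{-1/4}(\log\log N)^{-1}$. Negative $\theta$ are allowed in (1), so it also produces very small non-zero values. For $\theta=(\alpha,\beta)$, write
\[
L^\theta=L_1^\alpha L_2^\beta,\qquad \kappa(\theta)=\tfrac12\alpha(\alpha-1)+\tfrac12\beta(\beta-1).
\]

\begin{cor}\label{C1}
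{\rm(1)} There is $c>0$ such that, for every open set $U\subset\R^2$,
\[
\liminf_{N\to\infty}\ \omega\Bigl\{\pi\in\cF:\ \frac{z(\pi)+\frac12\Lambda\1}{\sqrt\Lambda}\in U,\ \lambda_S(\pi)\in\cJ\Bigr\}\geq c\int_Ue^{-|z|^2/2}\,dz .
\]
In particular, a positive harmonic proportion of $\cF$ has $L_1L_2\neq0$ and $\lambda_S(\pi)\in\cJ$.

{\rm(2)} For every $\theta\in\R^2$ and large $N$ we have $\sum_{L_1L_2\neq0}\omega L^\theta\gg(\log N)^{\kappa(\theta)}$. If $\theta\in\cT$, this is the exact order.
\end{cor}

With the weights $\omega L_1L_2$ we obtain an asymptotic formula. It refines the equidistribution theorem of \cite{ST} for prime levels.

\begin{thm}\label{T2}
Let $h=h(N)\to\infty$, however slowly. Uniformly over squares $U\subset\R^2$ of side $h$,
\begin{align*}
\sum_{\substack{z(\pi)\in U\\ \lambda_S(\pi)\in\cJ}}\omega L_1L_2
=\frac{L_\fin(1,\eta)\,\mu_S^\eta(\cJ)}{2\pi\Lambda}\int_U\exp\Bigl(-\frac{|z-\frac12\Lambda\1|^2}{2\Lambda}\Bigr)dz+o\Bigl(\frac{h^2}{\Lambda}\Bigr).
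\end{align*}
\end{thm}

Summing over squares gives a central limit theorem. With these weights, $\log L_1$ and $\log L_2$ are asymptotically Gaussian of mean $\Lambda/2$ and variance $\Lambda$, independent of each other and of $\lambda_S(\pi)$.

These results fall short of the Keating--Snaith conjecture. Without the factor $L_1L_2$ we obtain orders of magnitude and no asymptotic formula; the conjectured formula would imply that almost all forms of root number $+1$ have $L_1\neq0$. Nor do we improve the subconvex bounds, the other subject of \cite{ST}, where the Weyl exponent has since been reached (\cite{WX}).

The proofs use four twisted moments, with the weights $1$, $L_1L_2$, $L_1^2$ and $L_1L_2^2$. The last one is accessible because the hyperbolic term of the trace formula is negligible for Hecke operators of norm well beyond $\sqrt N$. (For twisted moments of a single Hilbert modular $L$-function, see \cite{WYZ2}.) Since $\1$ lies inside $\cT$, the moments with weights $1$, $L_1^2$, $L_1L_2^2$ control both tails of both $L$-values under the weight $L_1L_2$, and no fourth moment is needed. Products of truncated exponentials over blocks of primes, and the decomposition according to the first atypical block, come from Harper \cite{Ha} and from \cite{RS1}. Their use for lower bounds follows Heap and Soundararajan \cite{HS}. Dirichlet polynomials that confine a prime sum to a short interval appear in \cite{ABR} and \cite{AB1}. Here a single square, \eqref{W}, both shifts the mean of the prime sums and confines them to a bounded region.

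The article is arranged as follows. In \S2 we set up a random model for the Hecke eigenvalues, and in \S3 we express the four moments in this model. In \S4 we construct and estimate the mollified measures. The lower bounds are proved in \S5, the upper bounds in \S6, and Theorem \ref{T2} in \S7.

\medskip\noindent
{\bf Basic notation and convention.} Implied constants may depend on $F,l,\eta,S,\cJ$ and $A$, and $N$ is sufficiently large. The letters $\fa,\fb$ denote integral ideals prime to $\fn\ff$, and $\fp$ denotes a prime not dividing $\fn\ff$. We write $q=\nr(\fp)$ and $u=q^{-1/2}$. The number of divisors of $\fa$ is $\tau(\fa)$.

\section{Preliminaries}

\subsection{The random model}
Let the $x_\fp$ be independent random variables with the Sato--Tate law $\mu^{\rm ST}$ on $[-2,2]$, and let $\E$ denote expectation. Define polynomials $X_m$ by
\[
Z(w;x)=(1-wx+w^2)^{-1}=\sum_{m\geq0}X_m(x)w^m .
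\]
The products $\lambda(\fa)=\prod_{\fp^m\|\fa}X_m(x_\fp)$ are orthonormal. A polynomial in the $x_\fp$ has a unique expansion $B=\sum b(\fa)\lambda(\fa)$, and the largest $\nr(\fa)$ that occurs is its \emph{length}. We also regard $B$ as a function on $\cF$ by setting $x_\fp=\lambda_\pi(\fp)$, which lies in $[-2,2]$ by \cite{Bl}.

For $|w|,|w'|<1$, Cauchy's identity gives
\begin{equation}\label{Cauchy}
(1-ww')\,\E[Z(w;x)Z(w';x)X_m(x)]=\sum_{k=0}^mw^kw'^{\,m-k}.
\end{equation}
The measure of \cite[Theorem 1.1]{ST} is $\mu_S^\eta=\prod_{\fp\in S}\mu_\fp^\eta$, where
\[
d\mu_\fp^\eta=(1-\eta(\fp)q^{-1})\,Z(u;x)\,Z(\eta(\fp)u;x)\,d\mu^{\rm ST}(x).
\]
For $|w|\leq3/4$ and $x\in[-2,2]$ we have
\begin{equation}\label{logZ}
\log Z(w;x)=wx+\tfrac12w^2(X_2(x)-1)+O(|w|^3).
\end{equation}
We use Mertens' estimates freely:
\[
\sum_{q\leq Y}\frac1q=\log\log Y+O(1),\qquad\sum_{q\leq Y}\frac{\eta(\fp)}q\ll1,\qquad\sum_{q\le Y}\frac{\log q}q\ll\log Y.
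\]

\subsection{Truncated exponentials}
Put $e_k(w)=\sum_{n\leq k}w^n/n!$. For even $k$ this is positive on $\R$. Since $\sum_{n>k}|w|^n/n!\leq2^{-k}e^{2|w|}$, we have
\begin{equation}\label{trunc}
|e^{-w}e_k(w)-1|\leq2^{-k}e^{3|w|}\qquad(w\in\C).
\end{equation}

\subsection{The Petersson formula}
We quote the following standard consequence of the Petersson formula over $F$ and Weil's bound (\cite{Tr}). There are $c_0,\delta_0>0$ such that
\begin{equation}\label{Pet}
\sum_{\pi\in\cF}\omega\,\lambda_\pi(\fa)=c_0\,\E[\lambda(\fa)]+O(N^{-\delta_0})\qquad(\nr(\fa)\leq N^{\delta_0}).
\end{equation}

\section{The relative trace formula and twisted moments}

\begin{prop}\label{P1}
Let $\nr(\fa)\leq N^{3/5}$ and $r(\fa)=\sum_{\fd\mid\fa}\eta(\fd)$. There are constants $c_1,c_2$, depending only on $F$ and $l$, such that
\begin{align}
\sum_{\pi\in\cF}\omega L_1L_2\lambda_\pi(\fa)&=L_\fin(1,\eta)\frac{r(\fa)}{\nr(\fa)^{1/2}}+O(N^{-1/2}),\label{M11}\\
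\sum_{\pi\in\cF}\omega L_1^2\lambda_\pi(\fa)&=\frac{\tau(\fa)}{\nr(\fa)^{1/2}}\Bigl(c_1+\frac{c_2}2\log\frac N{\nr(\fa)}\Bigr)+O(N^{-1/2}).\label{M20}
\end{align}
\end{prop}

\begin{proof}
Apply \cite[Theorems 9.1--9.3]{ST}, first to $\eta$ and then to the trivial character, with the test function $X_m$ at each $\fp^m\|\fa$. In the notation of that paper, $X_m=\alpha^{(m)}+\alpha^{(m-2)}+\cdots$, where a final term $\alpha^{(0)}$ is halved. Our $\omega$ is normalized so that the forms of conductor $\fn$ give the left-hand sides above. There are $O(1)$ forms of level one. Their weights in \cite[Lemma 6.2]{ST} are bounded, so they contribute $O(\tau(\fa)/N)$.

\emph{The unipotent term.} The formulas in \cite[Proposition 11.1]{ST} telescope to
\[
U^{\eta_\fp}_\fp(X_m)=-q^{-m/2}\sum_{k=0}^m\eta(\fp)^k,\qquad U_\fp'(X_m)=\tfrac12m(m+1)q^{-m/2}\log q .
\]
The first formula also holds for the trivial character. These give the stated main terms.

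\emph{The hyperbolic term.} This is a sum over $b\in F\setminus\{0,-1\}$ of products of local integrals. Put $\fc=\fn\ff^{-1}\fa^{-1}$ and $H(b)=\prod_{v\mid\infty}(1+|b|_v)$. By the exact formulas in \cite[Lemmas 10.2, 10.4, 10.5, 10.9]{ST}, only $b\in\fc$ contribute. The integral at $\fp^m\|\fa$ is
\[
\ll q\,(m+1)^3\bigl(1+|{\rm ord}_\fp b|+|{\rm ord}_\fp(b+1)|\bigr).
\]
It is $O(1)$ at a prime where the character ramifies, and at most $1+{\rm ord}_v(b(b+1))$ at every other finite place $v$. By the divisor bound, the product over the finite places is $\ll\nr(\fa)(NH(b))^\e$.

By \cite[Lemma 10.15]{ST} and $l_v\geq6$, the integral at $v\mid\infty$ is
\[
\ll(1+|b|_v)^{-3}\bigl(1+\bigl|\log|b|_v\bigr|+\bigl|\log|b+1|_v\bigr|\bigr).
\]
Both $b$ and $b+1$ are non-zero elements of $\ff^{-1}\fa^{-1}$, so these logarithms are $O(\log(NH(b)))$. We have $H(b)\geq\nr(\fc)\gg N^{2/5}$. The number of $b\in\fc\setminus\{0\}$ with $H(b)\leq T$ is $\ll T^{1+\e}/\nr(\fc)$, because there are $O(T/\nr(\fc))$ possible ideals $(b)$, and each has $O(T^\e)$ such generators by the unit theorem. Hence the hyperbolic term is $\ll N^\e\nr(\fa)\nr(\fc)^{-3}\ll N^{-1/2}$.
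\end{proof}

For $(a,b)=(0,0),(1,1),(2,0),(1,2)$ define the following functions of $x_\fp$, omitting that variable from the notation:
\begin{align*}
Z^{00}_{\fp,s}&=1,& Z^{11}_{\fp,s}&=Z(u)Z(\eta(\fp)u),\\
Z^{20}_{\fp,s}&=Z(u)Z(uq^{-s}),& Z^{12}_{\fp,s}&=Z(u)Z(\eta(\fp)u)Z(\eta(\fp)uq^{-s}).
\end{align*}

\begin{prop}\label{P2}
There is $\delta>0$ with the following property. For $2\leq Y\leq N$ and each of the four pairs $(a,b)$, there is a complex measure $m^{ab}$ on the disc $|s|\leq1/\log N$ such that
\[
\sum_{\pi\in\cF}\omega L_1^aL_2^bB=\int\E\Bigl[B\prod_{q\leq Y}Z^{ab}_{\fp,s}\Bigr]dm^{ab}(s)+O(N^{-\delta})
\]
for every polynomial $B$ in the $x_\fp$ with $q\leq Y$ that has length at most $N^\delta$ and satisfies $\E|B|^2\leq N^\delta$. The total variation of $m^{ab}$ is $O(\log N/\log Y)$. The measure $m^{11}$ is a point mass at $0$, of size
\[
m_Y=L_\fin(1,\eta)\prod_{q\leq Y}(1-\eta(\fp)q^{-1})\asymp1 .
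\]
\end{prop}

\begin{proof}
The coefficients of $B$ have $\ell^1$-norm $O(N^\delta)$. So it suffices to treat $B=\lambda(\fb)$, $\nr(\fb)\leq N^\delta$, with an error $O(N^{-2\delta})$. The cases $(0,0)$ and $(1,1)$ follow from \eqref{Pet}, \eqref{M11} and \eqref{Cauchy}.

By \eqref{Cauchy},
\[
\prod_{q\leq Y}(1-q^{-1-s})\,\E\Bigl[\lambda(\fb)\prod_{q\leq Y}Z^{20}_{\fp,s}\Bigr]=\nr(\fb)^{-1/2}\sum_{\fd\mid\fb}\nr(\fd)^{-s}.
\]
The main term of \eqref{M20} is the residue at $0$ of this function times $(c_1+c_2/s)N^{s/2}/s$. Write the residue as an integral over $|s|=1/\log N$. On this circle $\prod_{q\leq Y}|1-q^{-1-s}|\ll1/\log Y$. This settles the case $(2,0)$.

If $L_2\neq0$, then $\pi\otimes\eta$ has root number $+1$, and its conductor is $\fn\ff^2$. Up to a negligible contribution from the multiples of $\fn$, the approximate functional equation reads
\[
L_2=2\sum_\fa\frac{\eta(\fa)\lambda_\pi(\fa)}{\nr(\fa)^{1/2}}\,\frac1{2\pi i}\int_{(2)}G(s)\Bigl(\frac{\sqrt N}{\nr(\fa)}\Bigr)^s\frac{ds}s ,
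\]
where $G(s)=(D_F\nr(\ff))^sL_\infty(1/2+s,\pi)/L_\infty(1/2,\pi)$ does not depend on $\pi\in\cF$. Truncate the sum at $\nr(\fa)\leq N^{1/2+\delta}$, expand $\lambda(\fa)\lambda(\fb)$ by the Hecke relations, and apply \eqref{M11}. The total error is $O(N^{-1/4+2\delta})$. Removing the truncation from the main term, we obtain
\begin{equation}\label{cubic}
\frac{2L_\fin(1,\eta)}{2\pi i}\int_{(2)}G(s)N^{s/2}\prod_\fp\Bigl\{\int X_{{\rm ord}_\fp\fb}\,Z(\eta(\fp)uq^{-s})\,d\mu_\fp^\eta\Bigr\}\frac{ds}s .
\end{equation}
By \eqref{Cauchy}, the factor at $\fp\nmid\fb$ is $(1-q^{-1-s})^{-1}(1-\eta(\fp)q^{-1-s})^{-1}$. The factors at $\fp\mid\fb$ are holomorphic and bounded for ${\rm Re}\,s\geq-1/4$. In this region the Euler product is therefore $\zeta_{F,\fin}(1+s)L_\fin(1+s,\eta)$ times a holomorphic function of size $O(\nr(\fb)^\e)$. Moving the contour to ${\rm Re}\,s=-1/4$ gives the residue at $0$ and an error $O(N^{-1/8+\e})$.

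The integrand of \eqref{cubic}, including the factor $2L_\fin(1,\eta)$, equals
\[
2m_Y\,G(s)N^{s/2}s^{-1}\,\zeta^*(1+s)L^*(1+s,\eta)\,\E\Bigl[\lambda(\fb)\prod_{q\leq Y}Z^{12}_{\fp,s}\Bigr].
\]
Here the asterisk removes the Euler factors at infinity, at the primes dividing $\fn\ff$, and at $q\leq Y$. On $|s|=1/\log N$ we have $\zeta^*(1+s)\ll\log N/\log Y$ and $L^*(1+s,\eta)\ll1$. This settles the case $(1,2)$.
\end{proof}

\section{Mollified measures}

\subsection{Construction}
We may assume $A\geq2$. Let $\theta=(\alpha,\beta)\in[-A,A]^2$. Define the integer $J$ by $\Lambda^4\leq2^J<2\Lambda^4$, and set $N_j=N^{4^{-j}}$. Divide the primes into blocks
\[
I_J=\{\fp:q\leq N_J\},\qquad I_j=\{\fp:N_{j+1}<q\leq N_j\}\quad(1\leq j<J).
\]
Then $S\subset I_J$. Put
\[
v_\fp=u\,(1,\eta(\fp))\in\R^2,\qquad P_j=\sum_{\fp\in I_j}x_\fp v_\fp=(P_j^{(1)},P_j^{(2)}).
\]
For $j<J$ we have $\sum_{\fp\in I_j}|v_\fp|^2\ll1$. For $t,t'\in\R^2$ we have
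\begin{equation}\label{cov}
\sum_{\fp\in I_J}(t\cdot v_\fp)(t'\cdot v_\fp)=\Lambda\,t\cdot t'+O(|t||t'|\log\Lambda).
\end{equation}

Let $k_0$ be a sufficiently large constant. The objects below depend on an index $k$ with $k_0\leq k\leq J$. \emph{Implied constants are independent of $k$ unless $k$ appears as a subscript.} Put
\[
P=\sum_{j=k}^JP_j,\qquad\rho=\exp\Bigl(\sum_{q\leq N_k}\frac1{2q}\Bigr),\qquad\cZ=\E[e^{\theta\cdot P}].
\]
By Mertens' estimates,
\begin{equation}\label{rho}
\rho^2\asymp4^{-k}\log N,\qquad\cZ\asymp\rho^{|\theta|^2}.
\end{equation}
For $n=1,2$ define the positive mollifiers and the mollified values by
\[
M_n=\rho\prod_{j=k}^Je_{2^j}(-P_j^{(n)}),\qquad\xi_n=L_nM_n .
\]
When $L_1L_2\neq0$, put $R=(\log\xi_1,\log\xi_2)$.

Fix a smooth function $g\geq0$ on $\R^2$, supported in the unit disc, with $\int g=1$. For $y\in\R^2$ set
\begin{equation}\label{W}
W_y=\biggl|\int_{\R^2}g(t)\,e^{-it\cdot y}\prod_{j=k}^Je_{2^j}\bigl((\tfrac12\theta+it)\cdot P_j\bigr)\,dt\biggr|^2 .
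\end{equation}
This is a non-negative polynomial in the $x_\fp$. For each of the four pairs $(a,b)$ we obtain a positive measure on $\cF$,
\[
\nu_y^{ab}=\cZ^{-1}\omega\,\xi_1^a\xi_2^b\,W_y .
\]
Finally, define the set of typical forms
\[
\cG_k=\{\pi\in\cF:\ |P_j|\leq2^{j/2}\text{ for }k\leq j\leq J\}.
\]

\subsection{Pointwise estimates}

\begin{lem}\label{L1}
Let $\pi\in\cG_k$. Then $M_n=\rho\,e^{-P^{(n)}}(1+O(2^{-k}))$, so that
\begin{equation}\label{zPR}
z(\pi)=P+R-(\log\rho)\1+O(1)
\end{equation}
if $L_1L_2\neq0$. Moreover $W_y=e^{\theta\cdot P}K_\pi(P-y)$, where $K_\pi\geq0$ does not depend on $y$ and satisfies
\begin{gather*}
K_\pi(w)\ll(1+|w|)^{-4},\qquad K_\pi(w)\gg1\quad(|w|\leq1),\\
\int_{\R^2}K_\pi=(2\pi)^2\|g\|_2^2\,(1+O(2^{-k})).
\end{gather*}
\end{lem}

\begin{proof}
By \eqref{trunc}, $e_{2^j}(w)=e^w(1+O(2^{-j}))$ whenever $w\ll2^{j/2}$. This gives the first assertion. It also shows that the product in \eqref{W} is $e^{(\theta/2+it)\cdot P}\Phi(t)$, where $\Phi$ is holomorphic and equals $1+O(2^{-k})$ for $t\in\C^2$, $|t|\leq2$. Thus $K_\pi(w)=|\int g(t)\Phi(t)e^{it\cdot w}dt|^2$. The upper bound follows from Cauchy's estimates and integration by parts. The lower bound follows from $\cos1>1/2$. The last formula is Plancherel's theorem.
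\end{proof}

\begin{lem}\label{L2}
For $(\alpha',\beta')$ in a compact subset of $\cT$, there is $c>0$ such that
\[
\xi_1^{\alpha'}\xi_2^{\beta'}\leq e^{-c|R|}\,(1+\xi_1^2+\xi_1\xi_2^2)\qquad(L_1L_2\neq0).
\]
\end{lem}

\begin{proof}
Choose $c$ so that the disc of radius $c$ about $(\alpha',\beta')$ lies in $\cT$. The maximum of the linear function $w\mapsto w\cdot R$ on this disc is at most its maximum over the three vertices. Now exponentiate.
\end{proof}

\subsection{Mean values}
Let $\E_\theta[\,\cdot\,]=\cZ^{-1}\E[e^{\theta\cdot P}\,\cdot\,]$. The $x_\fp$ remain independent under $\E_\theta$. For $q\leq N_k$, the density of $x_\fp$ with respect to $\mu^{\rm ST}$ is $1+(\theta\cdot v_\fp)x+O(u^2)$. For these primes put
\[
D_\fp=Z^{ab}_{\fp,s}\exp\Bigl(-(a,b)\cdot v_\fp\,x_\fp+\frac{a+b}{2q}\Bigr),\qquad D=\prod_{q\leq N_k}D_\fp .
\]
We write $D^{11}$ for $D$ when $(a,b)=(1,1)$. It is positive and independent of $s$.

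\begin{prop}\label{P3}
The following hold uniformly in $y\in\R^2$ and $\theta\in[-A,A]^2$.
\begin{enumerate}
\item For each of the four pairs, $\nu_y^{ab}(1+|P_{k-1}|^8)\ll4^k/\Lambda$.
\item $\nu_y^{11}(\cF)\ll1/\Lambda$ and $\nu_y^{11}(\cF\setminus\cG_k)\ll2^{-k}/\Lambda+\Lambda^{-2}$.
\item $\E_\theta[D^{11}]\asymp1$. For fixed $k$ and a fixed polynomial $Q$ in $(x_\fp)_{\fp\in S}$,
\[
\nu_y^{11}(Q)=\frac{2\pi\|g\|_2^2}{\Lambda}\Bigl(m_{N_k}\E_\theta[QD^{11}]\,e^{-|y-\theta\Lambda|^2/2\Lambda}+O_Q(2^{-k})+o(1)\Bigr).
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Passage to the model.} Put $\Gamma=\sum_{j=k}^J2^{-j}|P_j|^2$, which exceeds $1$ outside $\cG_k$. Let $\Psi$ be one of $1$, $Q$, $\Gamma$, $|P_{k-1}|^8$. The polynomial $M_1^aM_2^bW_y\Psi$ has length $N^{O(2^{-k})+o(1)}$. By Hoeffding's inequality, for fixed $C$, we have $\E[e^{C|P_j|}]\ll1$ if $j<J$ and $\E[e^{C|P_J|}]\leq(\log N)^{O(1)}$. The same holds for $\E_\theta$. Since $|e_{2^j}(w)|\leq e^{|w|}$ and the blocks are independent, our polynomial has mean square $(\log N)^{O(1)}$. So Proposition \ref{P2} applies once $k_0$ is large.

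Open the square in \eqref{W}, with variables $t,t'$, and put $\sigma=t-t'$. For each $j$, write the product of the $a+b+2$ truncated exponentials of $P_j$ as
\[
\exp\bigl((\theta+i\sigma-(a,b))\cdot P_j\bigr)\,(1+r_j).
\]
For the first three choices of $\Psi$, Proposition \ref{P2} with $Y=N_k$ gives
\begin{align}
\nu_y^{ab}(\Psi)&=\iiint g(t)g(t')e^{-i\sigma\cdot y}\,\Xi\ dm^{ab}(s)\,dt\,dt'+O(N^{-\delta}),\label{model}\\
\Xi&=\E_\theta\Bigl[\Psi\,D\,e^{i\sigma\cdot P}\prod_{j=k}^J(1+r_j)\Bigr].\notag
\end{align}
For $\Psi=|P_{k-1}|^8$, take $Y=N_{k-1}$. The result is the expression for $\Psi=1$, with the measure belonging to this $Y$ and with the extra factor $\E[|P_{k-1}|^8\prod_{\fp\in I_{k-1}}Z^{ab}_{\fp,s}]\ll1$. In both cases $m^{ab}$ has total variation $O(4^k)$.

\emph{Norm estimates.} Let $\|\cdot\|_p$ be the $L^p$-norm for $\E_\theta$, with $p$ fixed. By \eqref{trunc} and the exponential moments above, $\|r_j\|_p\ll2^{-j}$ for all $j\leq J$. By independence of the blocks,
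\begin{equation}\label{rj}
\Bigl\|\prod_{k\leq j<J}(1+r_j)-1\Bigr\|_p\leq\prod_{k\le j<J}(1+\|r_j\|_p)-1\ll2^{-k}.
\end{equation}
Put $\gamma_\fp=u^3+u^2\log q/\log N$, so that $\sum_{q\leq N}\gamma_\fp\ll1$. By \eqref{logZ},
\[
\log D_\fp=\tfrac12(a+b)u^2X_2(x_\fp)+\e_\fp ux_\fp+O(\gamma_\fp),
\]
where $\e_\fp$ is $0$ or $\pm(q^{-s}-1)$, and is therefore $O(\log q/\log N)$. Both $x_\fp$ and $X_2(x_\fp)$ have mean $O(u)$ under $\E_\theta$. Hence $\E_\theta|D_\fp|^p=1+O(\gamma_\fp)$, and every subproduct of $D$ has bounded $L^p$-norm. As each factor of $D^{11}$ is bounded below, we also get $\E_\theta[D^{11}]\asymp1$.

\emph{Proof of {\rm(1)} and {\rm(2)}.} For $|\sigma|\leq2$, Taylor's formula gives
\[
\E_\theta[D_\fp e^{i\sigma\cdot v_\fp x_\fp}]=\exp\bigl(i(\sigma\cdot v_\fp)(\theta\cdot v_\fp)-\tfrac12(\sigma\cdot v_\fp)^2\bigr)+O(\gamma_\fp).
\]
By \eqref{cov}, the product of these factors over $\fp\in I_J\setminus S$ is $O(e^{-|\sigma|^2\Lambda/4})$.

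Deleting $r_J$ from $\Xi$ costs $O(\Lambda^{-2})$. So does deleting the term $2^{-J}|P_J|^2$ from $\Gamma$, because $\|P_J\|_p\ll\Lambda$. After these deletions the primes of $I_J\setminus S$ split off as an independent factor. H\"older's inequality for the remaining factor gives
\begin{equation}\label{Xi}
\Xi\ll e^{-|\sigma|^2\Lambda/4}+\Lambda^{-2}.
\end{equation}
If $\Psi=\Gamma$, the first term carries an extra factor $2^{-k}$. Inserting this in \eqref{model} proves (1) and (2).

\emph{Proof of {\rm(3)}.} By \eqref{Xi}, we may restrict to $|\sigma|\leq\Lambda^{-2/5}$. Under the product probability measure proportional to $D^{11}$ times the law of $\E_\theta$, the variable $x_\fp$ has mean $\theta\cdot v_\fp+O(u^2)$ and variance $1+O(u)$. By \eqref{cov}, the factor coming from $I_J\setminus S$ is therefore its value at $\sigma=0$ times
\[
\exp\bigl(i\Lambda\,\sigma\cdot\theta-\tfrac12\Lambda|\sigma|^2+o(1)\bigr).
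\]
The part of $P$ coming from the other primes has $L^p$-norm $O(\log\Lambda)$. In the remaining factor we may thus put $\sigma=0$ in the exponential, with an error $o(1)$. By \eqref{rj} we may delete the $r_j$, with an error $O_Q(2^{-k})$. Hence
\[
\Xi=e^{i\Lambda\sigma\cdot\theta-\Lambda|\sigma|^2/2}\bigl(\E_\theta[QD^{11}]+O_Q(2^{-k})+o(1)\bigr)+O(\Lambda^{-2}).
\]
Since $\int g(t)g(t-\sigma)dt=\|g\|_2^2+O(|\sigma|)$, the Gaussian integral over $\sigma$ gives (3).
\end{proof}

\section{Lower bounds}

\subsection{The proof of Theorem \ref{T1} (1)}
Under the probability measure used in the proof of Proposition \ref{P3} (3), the density of $(x_\fp)_{\fp\in S}$ with respect to Sato--Tate measure is bounded above and below, uniformly in $\theta$ and $k$. Approximate from below, by a polynomial, a continuous bump function supported in $\cJ$. This gives a fixed polynomial $Q$ that is at most the indicator function of $\cJ$ on $[-2,2]^S$ and satisfies $\E_\theta[QD^{11}]\gg1$.

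Take $y=\theta\Lambda$. By Proposition \ref{P3} (3), there is $c_3>0$ such that, for every sufficiently large fixed $k$ and all large $N$,
\[
\nu_y^{11}\{\lambda_S(\pi)\in\cJ\}\geq4c_3/\Lambda .
\]
We discard three sets, each of mass at most $c_3/\Lambda$.

The first is $\cF\setminus\cG_k$. By Proposition \ref{P3} (2), its mass is small enough for a large $k$, which we now fix.

The second is the part of $\cG_k$ where $|P-y|>C_1$. If $\pi\in\cG_k$, $n\in\Z^2$ and $|P-y-n|\leq1$, then $W_y\ll(1+|n|)^{-4}W_{y+n}$ by Lemma \ref{L1}. So this set has mass
\[
\ll\sum_{|n|\geq C_1-1}(1+|n|)^{-4}\,\nu_{y+n}^{11}(\cF)\ll C_1^{-2}/\Lambda,
\]
which is small enough for a large constant $C_1$.

The third is the set where $|R|>C_2$. Since $\1\in\cT$, Lemma \ref{L2} and Proposition \ref{P3} (1) bound its mass by
\[
e^{-cC_2}(\nu_y^{00}+\nu_y^{20}+\nu_y^{12})(\cF)\ll4^ke^{-cC_2}/\Lambda,
\]
which is small enough for a large constant $C_2$.

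Let $\Omega$ be the set of the remaining forms with $\lambda_S(\pi)\in\cJ$ and $L_1L_2\neq0$. Then $\nu_y^{11}(\Omega)\geq c_3/\Lambda$. By \eqref{zPR} and \eqref{rho}, every $\pi\in\Omega$ satisfies $z(\pi)=(\theta-\frac12\1)\Lambda+O(1)$. On $\Omega$ we also have $\xi_1\xi_2W_y\ll e^{\theta\cdot P}\ll e^{|\theta|^2\Lambda}$. Therefore
\[
\omega(\Omega)\gg\cZ e^{-|\theta|^2\Lambda}\Lambda^{-1}\gg(\log N)^{-|\theta|^2/2}\Lambda^{-1}.
\]
This proves the assertion. \qed

\subsection{The lower bounds in Corollary \ref{C1}}
Apply Theorem \ref{T1} (1) with $\theta=V/\Lambda$, where $V$ runs over $3C\Z^2\cap[-A\Lambda,A\Lambda]^2$. The resulting sets of forms are disjoint, and they have masses $\gg\Lambda^{-1}e^{-|V|^2/2\Lambda}$. Summing over those $V$ for which $V/\sqrt\Lambda$ lies in a finite union of closed squares contained in $U$ gives a Riemann sum for the Gaussian integral. Exhausting $U$ proves (1).

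For (2), choose $A>|\theta|$. Each $V$ with $|V-\theta\Lambda|\leq\sqrt\Lambda$ contributes
\[
\gg\Lambda^{-1}\exp\Bigl(-\frac{|V|^2}{2\Lambda}+\theta\cdot(V-\tfrac12\Lambda\1)\Bigr)\gg\Lambda^{-1}(\log N)^{\kappa(\theta)}
\]
to the moment, and there are $\gg\Lambda$ such $V$. \qed

\section{Upper bounds}

In this section $\theta$ lies in a fixed compact subset of $\cT$, and all sums are over forms with $L_1L_2\neq0$.

\begin{lem}\label{L3}
We have $\sum_{\pi\notin\cG_J}\omega L^\theta\ll(\log N)^{-10}$.
\end{lem}

\begin{proof}
We have $L^\theta\leq1+L_1^2+L_1L_2^2$. Put $m=\lfloor\Lambda\rfloor$ and $B=(2^{-J}|P_J|^2)^m$. This polynomial has length $N^{o(1)}$ and exceeds $1$ outside $\cG_J$. Hoeffding's inequality gives
\[
(\E B^2)^{1/2}\leq(Cm\Lambda2^{-J})^m\leq(C\Lambda^{-2})^m .
\]
The product $\prod_{q\leq N_J}Z_{\fp,s}^{ab}$ has mean square $(\log N)^{O(1)}$. The lemma follows from Proposition \ref{P2} with $Y=N_J$ and the Cauchy--Schwarz inequality.
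\end{proof}

\begin{lem}\label{L4}
For $k_0\leq k\leq J$ and $y,n\in\R^2$,
\[
\sum_{\substack{\pi\in\cG_k\\|P-y|\leq1,\ |R-n|\leq1}}\omega L^\theta\,(1+|P_{k-1}|^8)\ll8^ke^{-c|n|}\,\frac{(\log N)^{\kappa(\theta)}}\Lambda .
\]
\end{lem}

\begin{proof}
For the forms in the sum, Lemmas \ref{L1} and \ref{L2} give
\[
L^\theta\ll\rho^{-\alpha-\beta}e^{\theta\cdot P}\xi_1^\alpha\xi_2^\beta\ll\rho^{-\alpha-\beta}e^{-c|n|}(1+\xi_1^2+\xi_1\xi_2^2)\,W_y .
\]
By Proposition \ref{P3} (1), the sum is $\ll\rho^{-\alpha-\beta}\cZ\,4^ke^{-c|n|}/\Lambda$. Since $\kappa(\theta)\geq-1/4$, \eqref{rho} gives $\rho^{-\alpha-\beta}\cZ\asymp\rho^{2\kappa(\theta)}\ll2^k(\log N)^{\kappa(\theta)}$.
\end{proof}

\begin{prop}\label{P4}
Uniformly in $w\in\R^2$ and $k_0\leq k\leq J$,
\begin{align}
\sum_{\substack{\pi\in\cG_J\setminus\cG_k\\|z(\pi)-w|\leq1}}\omega L^\theta&\ll2^{-k}\,\frac{(\log N)^{\kappa(\theta)}}\Lambda,\label{U1}\\
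\sum_{\substack{\pi\in\cG_J\\|z(\pi)-w|\leq1}}\omega L^\theta&\ll\frac{(\log N)^{\kappa(\theta)}}\Lambda.\label{U2}
\end{align}
\end{prop}

\begin{proof}
Apply Lemma \ref{L4} with an index $j$ in place of $k$ and with $y,n\in\Z^2$. By \eqref{zPR}, the condition $|z(\pi)-w|\leq1$ leaves $O(1)$ choices of $y$ for each $n$. Summing over $n$ gives
\begin{equation}\label{U3}
\sum_{\substack{\pi\in\cG_j\\|z(\pi)-w|\leq1}}\omega L^\theta\,(1+|P_{j-1}|^8)\ll8^j\,\frac{(\log N)^{\kappa(\theta)}}\Lambda .
\end{equation}
On $\cG_j\setminus\cG_{j-1}$ we have $|P_{j-1}|^8>16^{j-1}$. Summing over $k<j\leq J$ proves \eqref{U1}. Adding \eqref{U3} for $j=k_0$ to \eqref{U1} for $k=k_0$ proves \eqref{U2}.
\end{proof}

\subsection{The proof of Theorem \ref{T1} (2)}
If $|z(\pi)-(\theta-\frac12\1)\Lambda|\leq C$, then $L^\theta\asymp(\log N)^{\kappa(\theta)+|\theta|^2/2}$. Cover the disc of radius $C$ by unit discs, and apply \eqref{U2} and Lemma \ref{L3}. \qed

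\subsection{The upper bound in Corollary \ref{C1} (2)}
Let $w=(\theta-\frac12\1)\Lambda+n$ with $n\in\Z^2$. Choose $t\in\R^2$ with $|t|=\Lambda^{-1/2}$ and $t\cdot n=|n|/\sqrt\Lambda$. Since $\kappa(\theta+t)=\kappa(\theta)+t\cdot(\theta-\frac12\1)+\frac12|t|^2$, the estimate \eqref{U2} for $\theta+t$ gives
\[
\sum_{\substack{\pi\in\cG_J\\|z(\pi)-w|\leq1}}\omega L^\theta\ll\frac{e^{\kappa(\theta+t)\Lambda-t\cdot w}}\Lambda\ll\frac{(\log N)^{\kappa(\theta)}}\Lambda\,e^{-|n|/\sqrt\Lambda}.
\]
Now sum over $n$ and add Lemma \ref{L3}. \qed

\section{The local limit theorem}

We prove Theorem \ref{T2}. Take $\theta=\1$. Then $\kappa(\theta)=0$, and $\cZ\asymp\rho^2$ by \eqref{rho}. Fix a polynomial $Q$ in $(x_\fp)_{\fp\in S}$ and an index $k\geq k_0$. Put $U'=U+\frac12\Lambda\1$ and
\[
\mathcal M=\frac{L_\fin(1,\eta)}{2\pi\Lambda}\int Q\,d\mu_S^\eta\ \int_{U'}e^{-|y-\Lambda\1|^2/2\Lambda}\,dy .
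\]

\begin{lem}\label{L5}
We have
\[
\sum_{\pi\in\cG_k,\ P\in U'}\omega L_1L_2\,Q=\mathcal M+\bigl(O_Q(2^{-k})+o(1)\bigr)\frac{h^2}\Lambda .
\]
\end{lem}

\begin{proof}
The definitions of $D^{11}$, $m_Y$ and $\mu_\fp^\eta$ give
\[
m_{N_k}\E_\theta[QD^{11}]=\rho^2\cZ^{-1}L_\fin(1,\eta)\int Q\,d\mu_S^\eta .
\]
On $\cG_k$, Lemma \ref{L1} gives
\[
\nu_y^{11}=\rho^2\cZ^{-1}\omega L_1L_2\,K_\pi(P-y)\,(1+O(2^{-k})).
\]
Let $\widetilde K_\pi=K_\pi/\int K_\pi$. By Lemma \ref{L1} and Proposition \ref{P3} (2), (3), we have uniformly in $y$
\begin{multline}\label{smooth}
\sum_{\pi\in\cG_k}\omega L_1L_2\,Q\,\widetilde K_\pi(P-y)\\
=\frac{L_\fin(1,\eta)}{2\pi\Lambda}\,e^{-|y-\Lambda\1|^2/2\Lambda}\int Q\,d\mu_S^\eta+\frac{O_Q(2^{-k})+o(1)}\Lambda .
\end{multline}
Integrate this over $y\in U'$. The integral of $\widetilde K_\pi(P-y)$ differs from the indicator of $P\in U'$ by $O((1+{\rm dist}(P,\partial U'))^{-2})$. If $P\notin U'$, the difference is also $O(h^2(1+{\rm dist}(P,U'))^{-4})$. By Lemma \ref{L1} and Proposition \ref{P3} (2), the forms in $\cG_k$ with $P$ in a given unit disc have $\omega L_1L_2$-mass $O(1/\Lambda)$. Summing over unit discs, the total difference is $O_Q(h/\Lambda)$, which is $o(h^2/\Lambda)$.
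\end{proof}

It remains to pass from $P$ to $z(\pi)$. Suppose that $\pi\in\cG_k$ and $|R-n|\leq1$ with $n\in\Z^2$. By \eqref{zPR} and \eqref{rho}, the conditions $z(\pi)\in U$ and $P\in U'$ agree unless $P$ lies within $O_k(1+|n|)$ of $\partial U'$. This neighbourhood is covered by $O_k(h(1+|n|)^2)$ unit discs. By Lemma \ref{L4}, the forms in $\cG_k$ for which the two conditions disagree have $\omega L_1L_2$-mass
\[
\ll_k\frac h\Lambda\sum_{n\in\Z^2}(1+|n|)^2e^{-c|n|}=o\Bigl(\frac{h^2}\Lambda\Bigr).
\]
By \eqref{U1} and Lemma \ref{L3}, the forms outside $\cG_k$ with $z(\pi)\in U$ have mass $(O(2^{-k})+o(1))h^2/\Lambda$. Together with Lemma \ref{L5}, this gives
\[
\limsup_{N\to\infty}\ \sup_U\ \frac\Lambda{h^2}\,\Bigl|\sum_{z(\pi)\in U}\omega L_1L_2\,Q-\mathcal M\Bigr|\ll_Q2^{-k}.
\]
The left-hand side does not depend on $k$, so it is zero. Finally, the boundary of $\cJ$ is a null set for $\mu_S^\eta$. The indicator function of $\cJ$ therefore lies between two polynomials on $[-2,2]^S$ whose $\mu_S^\eta$-integrals are arbitrarily close. Since $\omega L_1L_2\geq0$, Theorem \ref{T2} follows. \qed

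\end{document}
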